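\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{{\rm e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Double scaling limit of the ${\rm O}(n)$ matrix model]{Existence and universality of the double scaling limit of the ${\rm O}(n)$ matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenvalue density of the Bures measure is the case $n=1$ of the ${\rm O}(n)$ matrix model of two-dimensional quantum gravity. The critical exponents of this model have been known for over thirty years, but its eigenvalue statistics at the singular point were accessible only in a few integrable cases. We prove that the scaling limit exists and is universal for every $n\in(-2,2)$ and every Dyson index $\beta>0$. This holds at the hard edge, at the dense and dilute critical points, at all multicritical points, and throughout the double scaling windows around them. The convergence is in total variation with a power rate, and the spectrum may have any structure away from the origin. Each limit is characterized as the unique Gibbs state with a prescribed counting function.
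\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The eigenvalues of a density operator drawn from the Bures measure repel each other and are attracted by their mirror images in the origin~\cite{Hall,SZ03}. Once the trace condition is removed, their joint density belongs to the family
\begin{equation}\label{model}
p(x)\propto\prod_{j=1}^N x_j^a\,\e^{-\beta NV(x_j)}\prod_{1\le i<j\le N}\frac{|x_i-x_j|^\beta}{(x_i+x_j)^{\beta n/2}},\qquad x_j>0 .
\end{equation}
The Bures case is $n=1$ and $V(x)=x$, with $\beta=1,2,4$ for real, complex and quaternion states. For $\beta=2$ Forrester and Kieburg~\cite{FK} solved it by means of the Cauchy two-matrix model~\cite{BGS}, and found a new Pfaffian point process at the hard edge. They expected this limit to be decided by the pair interaction and not by the potential. They also pointed out a second origin of the density, in two-dimensional quantum gravity.

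Indeed, for $\beta=2$ and $a=-n/2$, Eq.~\eqref{model} is Kostov's ${\rm O}(n)$ model~\cite{Kos,GK}, which describes loops of weight $n$ on a random surface. Write $n=2\cos\pi\theta$ with $0<\theta<1$, and let
\begin{equation}\label{exponents}
\alpha_0=\theta,\quad \alpha_1=2-\theta,\quad \alpha_2=2+\theta,\quad \alpha_3=4-\theta,\quad\ldots
\end{equation}
be the numbers $|\theta+2l|$, $l\in\mathbb Z$, in increasing order. The fraction of eigenvalues in $(0,x]$ behaves like $x^{\alpha_m}$, where $m$ depends on $V$. The generic hard edge is $m=0$. The cases $m=1$ and $m=2$ are the dense and dilute critical points, the latter containing the critical Ising model at $n=1$. Larger $m$ are multicritical~\cite{KS,EZ}. The continuum theory is defined by the double scaling limit, in which $V$ approaches a critical potential as $N\to\infty$.

This limit has been computed order by order in the genus expansion~\cite{EK,BE}, and rigorous large $N$ expansions are available off criticality~\cite{BGK}. Neither approach shows that the eigenvalues near the origin have a limiting law. To our knowledge such laws have been obtained only for three values of $n$. For $n=0$ there is the hard edge of the $\beta$-ensembles~\cite{RR,RW}, and there are critical limits of Painlev\'e type at $\beta=2$, see e.g.~\cite{CK}. For $n=1$ and $\beta=2$ there is the result of Ref.~\cite{FK}. For $n=-1$ and $\beta=2$ the model is a Muttalib--Borodin ensemble, whose hard edge~\cite{Bor,WZ} and first critical point~\cite{WX} are known. All these results rest on a determinantal, Pfaffian or tridiagonal structure, and no such structure is known for general $n$. Likewise, general approaches to universality such as Refs.~\cite{BEY,BH} identify the limit with a process obtained from a solvable model.

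Here we construct the limit for all $n\in(-2,2)$, $\beta>0$, $a>-1$ and $m\ge0$. To every function
\begin{equation}\label{Phi}
\Phi_\lambda(x)=\lambda_0x^{\alpha_0}+\dots+\lambda_mx^{\alpha_m},\qquad \lambda\in\R^m\times(0,\infty),
\end{equation}
there corresponds exactly one infinite ${\rm O}(n)$ gas $\Pi_\lambda$ with $\Phi_\lambda(x)$ particles in $(0,x]$, up to a power of $\log x$ (theorem~\ref{thm:exist}). Near any potential with exponent $\alpha_m$, the points $N^{1/\alpha_m}x_j$ are described by $\Pi_\lambda$ up to an error $N^{-c}$ in total variation. The parameters $\lambda_j$ are explicit integrals of the equilibrium potential (theorem~\ref{thm:univ}). In particular the double scaling limit exists in every direction, with the predicted string susceptibility exponent (corollary~\ref{cor:double}). The potential has to be analytic at the origin, but only H\"older continuous elsewhere.

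The proof compares the model with smaller copies of itself. In the variable $\log x$, the inverse of the interaction generates a jump process whose jump density is a positive combination of the functions $\e^{-\alpha_j|t|}$. The positivity gives a maximum principle, and hence rigidity of the eigenvalues even at critical potentials. The exponential decay, together with a correlation inequality, shows that the origin forgets its boundary condition.

Several ingredients have precedents. Related jump processes occur in Budd's work on loop-decorated maps~\cite{Bu}. Resampling one particle to bound a potential is in the spirit of Ameur~\cite{Am} and Thoma~\cite{Th}, and passing from potentials to discrepancies is classical~\cite{AB}. Conditioning on distant eigenvalues follows Bourgade, Erd\H{o}s and Yau~\cite{BEY}, and the use of the loop equation follows Johansson~\cite{Joh}. Signed equilibrium measures are a familiar device in Riemann--Hilbert analyses of double scaling limits.

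In section~\ref{sec:recall} we set up the model and its potential theory. Section~\ref{sec:relation} contains the two estimates that relate ensembles of different size. The scaling limits are derived in section~\ref{sec:limit} and discussed in section~\ref{sec:discussion}. The longer proofs are given in the appendices.

\section{Recalling the ${\rm O}(n)$ matrix model}\label{sec:recall}

We fix the notation in subsection~\ref{sub:setting}, invert the interaction in subsection~\ref{sub:potential}, and identify the critical points in subsection~\ref{sub:critical}.

\subsection{Setting of the ${\rm O}(n)$ model}\label{sub:setting}

The parameters $\beta>0$, $a>-1$ and $n=2\cos\pi\theta\in(-2,2)$ are fixed. The constants $c,C>0$ may depend on them and may change from line to line. We regard functions and measures as living either on $x\in(0,\infty)$ or on $t=\log x\in\R$. \emph{Derivatives, densities, moments and convolutions always refer to $t$}, except in Eqs.~\eqref{model}, \eqref{gas} and the last paragraph of this subsection. The counting function of a measure $\sigma$ is $F_\sigma(x)=\sigma((0,x])$.

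With $x=\e^t$, $y=\e^s$ and $\kappa=1-n/2>0$, the pair interaction is
\begin{equation}\label{G}
G=-\log|x-y|+\frac n2\log(x+y)=-\kappa\max(t,s)+k(t-s),
\end{equation}
where
\[
k(t)=\sum_{p\ge1}\frac{\gamma_p}{p}\,\e^{-p|t|},\qquad \gamma_p=1-(-1)^p\frac n2>0 .
\]
Thus $k$ is even, and it is positive, decreasing and convex on $(0,\infty)$.

The \emph{gas of $M$ particles on $(0,R]$ with potential $U$} is the probability measure proportional to
\begin{equation}\label{gas}
\exp\Big[-\beta\sum_{i<j}G(x_i,x_j)-\beta\sum_jU(x_j)\Big]\prod_{j=1}^Mx_j^a\,dx_j .
\end{equation}
We identify a configuration with the measure $X=\sum_j\delta_{x_j}$. For two point processes, $d_r(P,Q)$ denotes the total variation distance between their restrictions to $(0,r]$.

We consider the model~\eqref{model} on $(0,1]$, so that $U=NV$. Up to a dilation this includes the half-line when $V$ is continuous and $V(x)/\log x\to\infty$. To see this, note that
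\[
G(x,y)\ge-\kappa\log(1+x)-\kappa\log(1+y),\qquad \int_1^2G(x,y)\,dx\le C-\kappa\log(1+y).
\]
By Jensen's inequality, the conditional law of one particle given the others is then at most $\e^{CN}x^a(1+x)^{\beta\kappa N}\e^{-\beta NV(x)}dx$. Hence all particles lie in a fixed interval, up to an exponentially small probability.

\subsection{Potential theory of the ${\rm O}(n)$ model}\label{sub:potential}

For a finite signed measure with a finite first moment let
\[
u_\sigma(t)=-\int G\,d\sigma=\kappa\int\max(t,s)\,d\sigma(s)-k*\sigma(t).
\]
Then $u_\sigma'=\cA F_\sigma$ as distributions, where $\cA f=\kappa f-k*f''$. The Fourier symbol of $\cA$ is
\begin{equation}\label{symbol}
\kappa+\sum_{p\ge1}\frac{2\gamma_p\,\xi^2}{p^2+\xi^2}=\frac{\pi\xi\,(\cosh\pi\xi-\cos\pi\theta)}{\sinh\pi\xi}.
\end{equation}
The logarithmic derivative of $\cosh\pi\xi-\cos\pi\theta=\kappa\prod_j(1+\xi^2/\alpha_j^2)$ gives its reciprocal,
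\begin{equation}\label{reciprocal}
\frac{\sinh\pi\xi}{\pi\xi\,(\cosh\pi\xi-\cos\pi\theta)}=\frac2{\pi^2}\sum_{j\ge0}\frac1{\xi^2+\alpha_j^2}.
\end{equation}
Therefore the inverse of $\cA$ is convolution with
\[
q(t)=\frac1{\pi^2}\sum_{j\ge0}\frac{\e^{-\alpha_j|t|}}{\alpha_j}.
\]
This function has a logarithmic singularity at $0$ and decays like $\e^{-\theta|t|}$. Putting $\cL f=(q*f)''$, we obtain
\begin{equation}\label{inversion}
F_\sigma=(q*u_\sigma)',\qquad \sigma=\cL u_\sigma .
\end{equation}
We apply $\cL$ only to functions with $\int_t^{t+1}|f|=O(1+|t|)$. If such a function is smooth near $t$, then
\begin{equation}\label{jump}
\cL f(t)=\int_0^\infty[f(t+s)+f(t-s)-2f(t)]\,J(s)\,ds,\qquad J(s)=\frac1{\pi^2}\sum_{j\ge0}\alpha_j\e^{-\alpha_j|s|}.
\end{equation}
Since $J>0$, there is a maximum principle.

\begin{lemma}\label{lem:max}
Let $f:\R\to[-\infty,\infty)$ be continuous and bounded above, and let $\cL f\ge0$ outside a closed set $S$. Suppose that $S$ carries a positive measure $\nu\ne0$ with finite mass and first moment, such that $k*\nu$ is bounded and continuous. Then $\sup_\R f=\sup_Sf$.
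\end{lemma}

\begin{proof}
The function $h=k*\nu-\frac\kappa2\int|t-s|\,d\nu(s)$ is bounded above and tends to $-\infty$ at $\pm\infty$. It differs from $-u_\nu$ by an affine function, so $\cL h=0$ outside $S$. For $\epsilon>0$ the function $f+\epsilon h$ attains its maximum. Suppose that no maximizer lies in $S$. After convolution with a sufficiently narrow mollifier, the maximum is then attained at a point where $\cL$ of the mollified function is non-negative. This contradicts Eq.~\eqref{jump}. Hence $f+\epsilon h\le\sup_Sf+\epsilon\sup h$, and we let $\epsilon\to0$.
\end{proof}

The exponents~\eqref{exponents} are distinguished by having analytic potentials. For $\alpha=\alpha_j$ and $\sigma=d(x^\alpha)$ on $(0,1]$, termwise integration gives
\begin{equation}\label{power}
u_\sigma(x)=-\frac\kappa\alpha+Y_\alpha(x),\qquad Y_\alpha(x)=\sum_{p\ge1}\frac{\gamma_p\,\alpha}{p(p-\alpha)}\,x^p,\qquad 0<x\le1 .
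\end{equation}
There is no term $x^\alpha$ because its coefficient is a multiple of the symbol~\eqref{symbol} at $\xi=\imath\alpha$. The absolute values of the coefficients of $Y_{\alpha_j}$ sum to at most $C\alpha_j$.

\subsection{Critical points of the ${\rm O}(n)$ model}\label{sub:critical}

Let $\cV$ be the space of real functions on $[0,1]$ that are H\"older continuous with a fixed exponent and extend to bounded holomorphic functions on a fixed disc $|x|<r_0\le1$. Its norm is the sum of the H\"older norm and the supremum over the disc.

The equilibrium measure $\mu_V$ minimizes $\frac12\iint G\,d\mu\,d\mu+\int V d\mu$ among probability measures on $[0,1]$. The kernel is non-negative and lower semicontinuous, and away from the origin it is the logarithmic kernel plus a smooth function. So Frostman's argument and the continuity principle apply~\cite{ST}. They show that, for a suitable constant, $u_V=u_{\mu_V}+{\rm const}$ is continuous on $(0,\infty)$ and satisfies
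\begin{equation}\label{EL}
u_V\le V\ \text{ on }(0,1],\qquad u_V=V\ \text{ on }\supp\mu_V .
\end{equation}
Both terms on the right of Eq.~\eqref{G} are non-negative on $(0,1]^2$. Hence $\mu_V$ has a finite first moment and $k*\mu_V$ is bounded on the support. By the convexity of $k$ it is bounded everywhere. Lemma~\ref{lem:max} and Eq.~\eqref{EL} now give, on all of $(0,\infty)$,
\begin{equation}\label{stability}
|u_{V}-u_{W}|\le\sup|V-W|,\qquad \tfrac12(u_V+u_W)\le u_{(V+W)/2}.
\end{equation}

Fix $0<\varepsilon<r_0/4$. For $V\in\cV$ with Taylor series $\sum_pv_px^p$ we define
\begin{equation}\label{cj}
c_j(V)=\frac1{\pi^2}\Big[\sum_{p\ge0}\frac{v_p\,\varepsilon^{p-\alpha_j}}{p-\alpha_j}+\int_\varepsilon^\infty u_V(y)\,y^{-\alpha_j-1}dy\Big].
\end{equation}
By Eq.~\eqref{stability}, each $c_j$ is a concave Lipschitz function on $\cV$, and $|c_j(V)|\le C\varepsilon^{-\alpha_j}$ on bounded sets. Let $\widetilde u_V$ be equal to $V$ on $(0,\varepsilon]$ and to $u_V$ on $(\varepsilon,\infty)$.

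\begin{proposition}\label{prop:expansion}
For $0<x<\varepsilon$ one has $(q*\widetilde u_V)'=\sum_{j\ge0}c_j(V)\,x^{\alpha_j}$. In particular, if $[0,\varepsilon]\subset\supp\mu_V$, this series equals $\mu_V((0,x])$.
\end{proposition}

\begin{proof}
With $\alpha=\alpha_j$, the $j$th term of $q$ contributes $\pi^{-2}$ times
\[
\int_t^\infty\e^{-\alpha(s-t)}\widetilde u_V\,ds-\int_{-\infty}^t\e^{-\alpha(t-s)}\widetilde u_V\,ds=\pi^2c_j(V)\,x^\alpha+\sum_{p\ge1}\frac{2p\,v_px^p}{\alpha^2-p^2}.
\]
The sum over $j$ converges absolutely, and $\sum_j(\alpha_j^2-p^2)^{-1}=0$ by Eq.~\eqref{reciprocal} at $\xi=\imath p$. The last claim follows from Eqs.~\eqref{inversion} and~\eqref{EL}.
\end{proof}

Suppose that $\supp\mu_V$ contains an interval starting at $0$. For small $\varepsilon$ the first non-zero coefficient $c_m(V)$ is then positive, and $\mu_V((0,x])\sim c_m(V)x^{\alpha_m}$. We say that \emph{$V$ has order $m$}. All orders occur, for instance for $V=Y_{\alpha_m}$. Given $V$ of order $m$, we always choose $\varepsilon$ so small that $\mu_V$ has a continuous positive density on $(0,2\varepsilon]$.

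\section{Relationship between ensembles of different size}\label{sec:relation}

We need two estimates. The first says that the particles follow their background charge very closely, whatever the potential. The second says that the remaining fluctuations have no influence on the origin.

\subsection{Going from potentials to particles}

The following proposition is proved in appendix~\ref{app:rigid}.

\begin{proposition}\label{prop:rigid}
Let $N\ge3$ and $L\ge\log N$. Let $\nu$ be a positive measure of mass $N$, supported in $-L\le t\le0$, with $u_\nu$ continuous. Suppose that a potential $U$ on $t\le0$ satisfies
\begin{gather*}
U\ge u_\nu-L\ \text{ everywhere},\qquad U\le u_\nu+L\ \text{ on }\supp\nu,\\
|U(t)-U(s)|\le L\ \text{ for }|t-s|\le\e^{-L}.
\end{gather*}
Then the gas of $N$ particles on $(0,1]$ with potential $U$ has one-point density at most $\e^{CL}$, and
\[
\sup|F_X-F_\nu|\le CL^2
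\]
with probability at least $1-N^{-10}$. The constant $C$ depends only on $\beta$, $a$ and $n$.
\end{proposition}

An additive constant in $U$ is irrelevant. Moreover, if $u_\nu=O(N)$ on $(0,1]$, it is enough that $\nu$ has mass $N+O(L)$. Normalizing the mass then changes $u_\nu$ and $F_\nu$ by $O(L)$.

\subsection{Going from large to small ensembles}

From now on $m$ is fixed and $\lambda$ ranges over a compact subset of $\R^m\times(0,\infty)$. All estimates are uniform on this set. Let $R=\e^T$ be large. We write $f\prec g$ if $|f|\le T^Cg$ for some constant $C$.

By Eq.~\eqref{power}, the signed measure $d\Phi_\lambda$ restricted to $(0,R]$ has on $(0,R]$, up to a constant, the potential
\begin{equation}\label{reference}
U_{\lambda,R}(x)=\sum_{j=0}^m\lambda_jR^{\alpha_j}\,Y_{\alpha_j}(x/R).
\end{equation}
Let $\cG(\lambda,R,A)$ be the class of gases of $M$ particles on $(0,R]$ with potential $U_{\lambda,R}+\varphi$, where $\varphi$ is absolutely continuous and
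\begin{equation}\label{class}
\begin{gathered}
|M-\Phi_\lambda(R)|\le T^A,\qquad\int_{-\infty}^T|\varphi'|\,dt\le T^A,\\
|\varphi'(t)|\le T^A\e^{t-T}\quad\text{for }t\le T-1 .
\end{gathered}
\end{equation}
We denote by $P_{\lambda,R}$ the member with $M=\lfloor\Phi_\lambda(R)\rfloor$ and $\varphi=0$.

Proposition~\ref{prop:rigid} applies to this class in the variable $x/R$, with $L\prec1$. Take for $\nu$ the restriction of $d\Phi_\lambda$ to $[x_0,R]$, where the constant $x_0$ is so large that $\nu$ is positive. The omitted part has potential $O(T)$, and $\varphi$ oscillates by at most $T^A$. Also $M\asymp R^{\alpha_m}$, and the functions $Y_{\alpha_j}$ are H\"older continuous. Hence every member of the class has one-point density at most $\exp(T^C)$, and satisfies
\begin{equation}\label{rigid}
\sup_x|F_X(x)-\Phi_\lambda(\min(x,R))|\prec1
\end{equation}
with probability at least $1-M^{-10}$.

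The function $\varphi$ will be the field of the charge fluctuations to the right of $R$.

\begin{lemma}\label{lem:exterior}
Let $B\ge2$ and $\delta=\exp(-T^B)$. Let $D$ be a locally finite signed measure on $s>T$ with $|D((T,s])|\le s^B$, whose restriction to $(T,T+\delta]$ has a density bounded by $R^B$. Then $\varphi(t)=\int k(s-t)\,dD(s)$ satisfies the conditions on $\varphi$ in Eq.~\eqref{class} with $A=2B+1$, for large $R$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
|\varphi'(t)|\le\int_T^\infty s^Bk''(s-t)\,ds\le CT^B|k'(T-t)|.
\]
This proves the pointwise condition. It also bounds the variation of $\varphi$ on $t\le T-\delta^2$ by $CT^Bk(\delta^2)\le CT^{2B}$. On $[T-\delta^2,T]$ we split $D$ at $T+\delta$. The near part contributes at most $R^B\int_0^\delta k=o(1)$ to the variation. The far part has derivative $O(T^B/\delta)$ and also contributes $o(1)$.
\end{proof}

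The central estimate is proved in appendix~\ref{app:local}.

\begin{proposition}\label{prop:local}
There is $c>0$ such that, for every $A$ and all sufficiently large $R$,
\[
d_{\sqrt R}(P,Q)\le R^{-c}\qquad\text{for all }P,Q\in\cG(\lambda,R,A).
\]
\end{proposition}

\section{Hard Edge and Double Scaling Limits}\label{sec:limit}

We can now construct the limiting processes.

\begin{theorem}\label{thm:exist}
Let $\beta>0$, $a>-1$, $-2<n<2$ and $m\ge0$. For every $\lambda\in\R^m\times(0,\infty)$ there is a point process $\Pi_\lambda$ on $(0,\infty)$ such that
\begin{equation}\label{limit}
d_{\sqrt R}(P_{\lambda,R},\Pi_\lambda)\le R^{-c}
\end{equation}
for large $R$, locally uniformly in $\lambda$. It depends continuously on $\lambda$ with respect to each $d_r$. It is the only point process with the following two properties.
\begin{itemize}
\item[(i)] For some constant $C$, almost surely $F_X(x)=\Phi_\lambda(x)+O(\log^Cx)$ as $x\to\infty$.
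\item[(ii)] For every $R$, given $M=F_X(R)$ and the points in $(R,\infty)$, the points in $(0,R]$ form the gas of $M$ particles with potential
\begin{equation}\label{gibbs}
U_{\lambda,R}(x)+\int_R^\infty k\big(\log(y/x)\big)\,d(F_X-\Phi_\lambda)(y).
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
By Eq.~\eqref{G}, for $R'>R$ the gas $P_{\lambda,R'}$ has property (ii), with the integral stopped at $R'$. Let $R^2\le R'\le R^4$. By Eq.~\eqref{rigid} and the bound on the one-point density, the measure $X-d\Phi_\lambda$ on $(R,R']$ satisfies the hypotheses of lemma~\ref{lem:exterior} for a large constant $B$, and $F_X(R)-\Phi_\lambda(R)\prec1$. This holds outside an event of probability $R^{-c}$. Up to this error, the restriction of $P_{\lambda,R'}$ to $(0,R]$ is therefore a mixture of members of $\cG(\lambda,R,A)$. Proposition~\ref{prop:local} gives $d_{\sqrt R}(P_{\lambda,R},P_{\lambda,R'})\le2R^{-c}$.

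Every $R'\ge R^2$ is reached from $R$ by a chain with $R_i^2\le R_{i+1}\le R_i^4$, and the errors along the chain sum to $O(R^{-c})$. So the restrictions of $P_{\lambda,R'}$ to any bounded interval converge in total variation. The limits are consistent and define $\Pi_\lambda$, and Eq.~\eqref{limit} holds with a smaller $c$.

For fixed $R$ and $M$, the gas with potential $U_{\lambda,R}$ is continuous in $\lambda$ in total variation. By proposition~\ref{prop:local} we may keep $M$ fixed while $\lambda$ varies slightly. Together with Eq.~\eqref{limit} this proves the continuity.

Property (i) follows from Eqs.~\eqref{rigid} and~\eqref{limit} by the Borel--Cantelli lemma along $R=4^i$. For (ii), fix $R$ and let $R'\to\infty$. Stop the integral~\eqref{gibbs} at $\sqrt{R'}$. By Eq.~\eqref{rigid} and (i), this changes the potential on $(0,R]$ uniformly by $o(1)$ in probability, both under $P_{\lambda,R'}$ and under $\Pi_\lambda$. Since $F_X(R)$ is tight, the corresponding gas changes by $o(1)$ in total variation. The two processes agree on $(0,\sqrt{R'}]$ up to $o(1)$, so (ii) passes to the limit.

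Conversely, let $Q$ satisfy (i) and (ii). Averaging $T$ over unit intervals, we find a sequence $R\to\infty$ along which $(T,T+\exp(-T^2)]$ is free of points with probability $1-o(1)$. By (i) and lemma~\ref{lem:exterior}, the conditional law in (ii) lies in $\cG(\lambda,R,A)$ with probability $1-o(1)$. Thus $d_{\sqrt R}(Q,P_{\lambda,R})\to0$ along the sequence, and $Q=\Pi_\lambda$.
\end{proof}

By (i), different $\lambda$ give mutually singular processes. A dilation by $r$ replaces $\lambda_j$ by $r^{-\alpha_j}\lambda_j$. Our second main result says that these processes describe the whole critical window.

\begin{theorem}\label{thm:univ}
Let $V\in\cV$ have order $m$, and let $V_N\to V$ in $\cV$. Suppose that the vectors $\lambda^{(N)}$ with components
\begin{equation}\label{times}
\lambda_j^{(N)}=N^{1-\alpha_j/\alpha_m}\,c_j(V_N),\qquad 0\le j\le m,
\end{equation}
are bounded. Let $Q_N$ be the law of the points $N^{1/\alpha_m}x_j$ in the model~\eqref{model} with potential $V_N$. Then there is $c>0$ such that, for large $N$,
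\[
d_{N^c}\big(Q_N,\Pi_{\lambda^{(N)}}\big)\le N^{-c}.
\]
In particular, if $\lambda^{(N)}\to\lambda$, then $Q_N\to\Pi_\lambda$ in total variation on every bounded interval.
\end{theorem}

Note that $\lambda^{(N)}_m\to c_m(V)>0$ automatically. The equilibrium measure of $V_N$ may have gaps close to the origin, so we replace it by a signed measure. This is done in appendix~\ref{app:signed}, with the following outcome.

\begin{proposition}\label{prop:signed}
Under the assumptions of theorem~\ref{thm:univ}, for large $N$ there is a finite signed measure $\sigma$ such that
\[
NV_N=u_\sigma+{\rm const}\quad\text{and}\quad F_\sigma(x)=N\sum_{j\ge0}c_j(V_N)\,x^{\alpha_j}\qquad\text{on }(0,\varepsilon).
\]
Moreover $\sup|F_X-F_\sigma|\le\log^CN$ with probability at least $1-N^{-10}$, and the one-point density is at most $\exp(\log^CN)$.
\end{proposition}

\begin{proof}[Proof of theorem~\ref{thm:univ}]
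Put $\ell=N^{-1/\alpha_m}$ and $R=N^\omega$, where $0<\omega<1/\alpha_m-1/\alpha_{m+1}$. We measure lengths in units of $\ell$ and condition on the points in $(R,\infty)$. Up to a constant, the remaining points feel the potential
\[
U_{\lambda^{(N)},R}(x)+N\sum_{j>m}c_j(V_N)(\ell R)^{\alpha_j}\,Y_{\alpha_j}(x/R)+\int_{s>T}k(s-t)\,d(X-\sigma)(s).
\]
The second term is a power series in $x/R$. The absolute values of its coefficients sum to $O(N(\ell R)^{\alpha_{m+1}})=o(1)$, so it satisfies the conditions on $\varphi$ in Eq.~\eqref{class}. For the same reason $F_\sigma(R)=\Phi_{\lambda^{(N)}}(R)+o(1)$.

By proposition~\ref{prop:signed}, outside an event of probability $N^{-c}$, lemma~\ref{lem:exterior} applies to the third term and $F_X(R)-F_\sigma(R)\prec1$. The conditional law then lies in $\cG(\lambda^{(N)},R,A)$. Proposition~\ref{prop:local} and theorem~\ref{thm:exist} complete the proof.
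\end{proof}

The choice $V_N=V$ gives universality for a fixed potential.

\begin{corollary}\label{cor:fixed}
If $V$ has order $m$, the points $(c_m(V)N)^{1/\alpha_m}x_j$ converge to $\Pi_{(0,\dots,0,1)}$, in total variation on bounded intervals and at a power rate. The limit depends only on $\beta$, $a$, $n$ and $m$.
\end{corollary}

For $n=1$ the linear potential has order $0$, since its level density diverges like $x^{-2/3}$~\cite{SZ04}. For $\beta=2$ the limit is thus, up to a dilation, the process of Ref.~\cite{FK}, and it is universal as expected there. The fixed trace condition is also harmless. By homogeneity the eigenvalues of a Bures state are $z_j=x_j/\sum_ix_i$, where $\sum_ix_i$ has a gamma distribution and $N^{-1}\sum_ix_i\to1/4$ in probability. Hence the points $N^4z_j$ converge in law to a dilation of $\Pi_{(1)}$, for real and quaternion states as well as complex ones.

Finally we move away from a critical point in an arbitrary direction.

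\begin{corollary}\label{cor:double}
Let $V$ have order $m\ge1$, let $W\in\cV$, and put
\[
V_N=V+N^{-(1-\theta/\alpha_m)}\,W .
\]
Then $Q_N\to\Pi_\lambda$ in total variation on bounded intervals, where
\[
\Phi_\lambda(x)=\lambda_0x^\theta+c_m(V)\,x^{\alpha_m},\qquad \lambda_0=\lim_{\eta\downarrow0}\frac{c_0(V+\eta W)}{\eta}.
\]
For sufficiently small $r_0$, every real value of $\lambda_0$ is attained by some $W$.
\end{corollary}

\begin{proof}
We have $c_j(V)=0$ for $j<m$. The limit $\lambda_0$ exists because $c_0$ is concave and Lipschitz. For $0<j<m$ the Lipschitz bound gives $\lambda_j^{(N)}=O(N^{(\theta-\alpha_j)/\alpha_m})\to0$. So theorem~\ref{thm:univ} applies.

For the last claim let $\sigma=d(\chi(x)x^\theta)$ and $W=u_\sigma$. Here $\chi$ is a smooth cutoff, equal to $1$ near $x=0$ and supported in an interval on which $\mu_V$ has a positive density. By Eq.~\eqref{power}, $W$ is analytic at $0$. For small $\eta>0$ the equilibrium measure of $V+\eta W$ is $\mu_V+\eta\sigma$, so $\lambda_0=1$. By concavity $-W$ gives $\lambda_0\le-1$. Non-negative multiples of $\pm W$ give all real values.
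\end{proof}

The exponent $1-\theta/\alpha_m$ equals $2/(2-\gamma_{\rm str})$ with $\gamma_{\rm str}=-2\theta/(\alpha_m-\theta)$. This is the string susceptibility of Refs.~\cite{Kos,KS}, namely $-\theta/(1-\theta)$ in the dense phase and $-\theta$ in the dilute phase.

\section{Discussion and Outlook}\label{sec:discussion}

We have shown that the eigenvalues of the ${\rm O}(n)$ model have universal scaling limits at the origin, for every order of criticality. The limits are probability measures, defined without reference to the genus expansion. They are labelled by $\beta$, $a$, $n$ and the finitely many parameters~\eqref{times}. The Meijer G-process of the Bures ensemble is one member of this family. No condition was imposed on the rest of the spectrum, so further cuts and singular points elsewhere have no effect on the limit.

Three questions remain open. First, theorem~\ref{thm:exist} characterizes $\Pi_\lambda$ but gives no closed formula for its correlation functions. For $\beta=2$ one may hope for integrable equations in the variables $\lambda_j$. Second, our results concern the eigenvalues. The singular part of the free energy requires a sharper rate than the one obtained here. Third, the value $n=2$ is excluded. There $\theta=0$, and the exponential decay of $q$ used in appendix~\ref{app:local} is lost.

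\appendix

\section{Proof of proposition~\ref{prop:rigid}}\label{app:rigid}

We first look at a single particle. Let $X^j=X-\delta_{t_j}$ and $f_j=u_{X^j}-U$. Given $X^j$, the position $t_j$ has the density
\[
p_j(t)=\exp\big[(a+1)t+\beta(f_j(t)-z_j)\big],\qquad t\le0,
\]
where $z_j$ is fixed by normalization. Consider an interval of length $\e^{-L}\le1/N$. On it, $p_j$ is $|\prod_{i\ne j}(x-x_i)|^\beta$ times a function that varies by a factor of at most $\e^{CL}$. By Markov's inequality for the derivative of a polynomial, the modulus of the product is at least half its maximum on a fraction $c/N^2$ of the interval. Since $\int p_j=1$, it follows that $p_j\le\e^{CL}$. This proves the bound on the one-point density.

In particular $f_j\le z_j+CL$ on $[-L,0]$, and so
\begin{equation}\label{upper}
u_{X^j}-u_\nu\le z_j+CL
\end{equation}
on $\supp\nu$. The left side is bounded above on $\R$, and its image under $\cL$ is $X^j-\nu$. By lemma~\ref{lem:max}, Eq.~\eqref{upper} holds on all of $\R$. Hence $p_j(t)\le\e^{CL+(a+1)t}$. Also, the conditional probability that $f_j(t_j)<z_j-y$ is at most $\e^{-\beta y}/(a+1)$. So for a large constant $C_1$, with probability at least $1-N^{-10}$ we have for all $i\neq j$
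\begin{equation}\label{good}
-C_1L\le t_j\le-\e^{-C_1L},\qquad|t_i-t_j|\ge\e^{-C_1L},\qquad f_j(t_j)\ge z_j-C_1L .
\end{equation}

The rest of the argument is deterministic. Assume Eq.~\eqref{good} and put $z=\min_jz_j$. Since $u_X\le u_{X^j}$ on $t\le0$, Eq.~\eqref{upper} gives $u_X-u_\nu\le z+CL$ on $\supp\nu$. By lemma~\ref{lem:max} this holds on $\R$. Let $\eta$ be a standard even, unimodal mollifier supported in $[-\delta,\delta]$, with $\delta=\e^{-C_1L}/(4N)$. The function
\[
w=(u_X-u_\nu)*\eta
\]
is bounded, because $X$ and $\nu$ have the same mass, and $w\le z+CL$.

For the lower bound let $|s-t_j|\le2\delta$. The separation in Eq.~\eqref{good} gives $u_{X^j}(s)\ge u_{X^j}(t_j)-C$, and the hypotheses give $u_\nu(s)\le U(t_j)+2L$. Furthermore $u_{\delta_{t_j}}*\eta\ge-CL$. Consequently
\[
w(t)\ge f_j(t_j)-CL\ge z-CL\qquad\text{for }|t-t_j|\le\delta,
\]
that is, on the support of $X*\eta$. Outside this set $\cL(-w)=\nu*\eta\ge0$. A third application of lemma~\ref{lem:max} yields $|w-z|\le CL$ on $\R$.

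By Eq.~\eqref{inversion},
\[
(F_X-F_\nu)*\eta*\eta=(q*\eta)'*(w-z).
\]
The function $q*\eta$ is even and unimodal, so $\|(q*\eta)'\|_1=2\,q*\eta(0)\le CL$. Thus the left side is at most $CL^2$ in modulus. The function $F_\nu$ is increasing, and $F_X$ changes by at most $1$ over a distance $4\delta$. Therefore
\[
F_\nu(t)\le F_\nu*\eta*\eta(t+2\delta)\le F_X(t+4\delta)+CL^2\le F_X(t)+1+CL^2 .
\]
The opposite inequality follows in the same way.\qed

\section{Proof of proposition~\ref{prop:local}}\label{app:local}

We couple the two gases monotonically, show that their mean counting functions nearly agree around $t=T/2$, and then compare their conditional laws to the left of that point.

\subsection*{Monotone coupling}
On the sublattice $t_1<\dots<t_M\le T$ of $\R^M$, the pair terms in the logarithm of the density~\eqref{gas} have mixed derivatives $\beta k''(t_i-t_j)\ge0$. So the density satisfies $p(t\vee s)\,p(t\wedge s)\ge p(t)\,p(s)$. For such densities any two increasing functions have non-negative covariance (the FKG inequality, see~\cite{KR}). In particular, reweighting by a decreasing function gives a stochastically smaller law.

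Let $P,Q\in\cG(\lambda,R,A)$ have the data $(M,\varphi)$ and $(\widetilde M,\widetilde\varphi)$. Define $P^-\in\cG(\lambda,R,A+1)$ by $M^-=\max(M,\widetilde M)$ and $(\varphi^-)'=|\varphi'|+|\widetilde\varphi'|$. The law of the $M$ smallest points of $P^-$ has a decreasing density with respect to $P$. Indeed $\varphi^--\varphi$ is increasing, and each additional point $s$ contributes the decreasing factor $1_{\{t_M<s\}}\prod_i\e^{-\beta k(s-t_i)}$. By Strassen's theorem~\cite{St} there is a coupling of $X\sim P$ and $X^-\sim P^-$ with
\[
H:=F_{X^-}-F_X\ge0 .
\]
The same is true for $Q$, so it suffices to bound $d_{\sqrt R}(P,P^-)$.

\subsection*{The loop equation}
Let $b(t)=1/\cosh[\frac\theta2(t-\frac T2)]$. We claim that
\begin{equation}\label{Hsmall}
\E\int Hb\,dt\prec R^{-\theta/8}.
\end{equation}
The function $q*b$ and its derivatives are $O(b)$, because $\int q(s)\e^{\theta|s|/2}ds<\infty$. Let $v=\chi\cdot(q*b)$. Here the smooth cutoff $\chi$ is supported in $[T/4,3T/4]$, equals $1$ on $[T/4+1,3T/4-1]$, and has derivatives bounded uniformly in $T$. Since $\cA(q*b)=b$,
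\begin{equation}\label{cutoff}
\|\cA v-b\|_1\le CR^{-\theta/8}.
\end{equation}
Let $\nu$ be $d\Phi_\lambda$ restricted to $(0,R]$, let $\rho$ be its density, and put $\psi=v/\rho$. On the support of $v$ we have $\rho\asymp\e^{\alpha_mt}$. Hence $\psi$ and its first three derivatives have $L^1$ norms $O(R^{-\theta/4})$.

Introduce the kernel
\[
\Psi(t,s)=\psi(t)\partial_tG+\psi(s)\partial_sG=[\psi(t)-\psi(s)]\,g(t-s)-\frac\kappa2[\psi(t)+\psi(s)],
\]
where $g(t)=-\frac12\coth\frac t2+\frac n4\tanh\frac t2$. It is smooth and bounded, with $\Psi(t,t)=-\psi'(t)-\kappa\psi(t)$, and it tends to $0$ when either variable tends to $+\infty$. Moreover
\begin{equation}\label{Psi}
\|\partial_t\partial_s\Psi\|_{L^1(\R^2)}\le CR^{-\theta/4}.
\end{equation}
For $|t-s|\le1$ this follows by writing the difference quotient of $\psi$ as an average of $\psi'$. For $|t-s|>1$ it follows from the exponential decay of $g'$ and $g''$.

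Integration by parts along the vector field $\sum_j\psi(t_j)\partial_{t_j}$ gives
\[
\E\Big[\int\psi_1\,dX-\frac\beta2\iint\Psi\,dX\,dX-\beta\int\psi\,(u_\nu'+\varphi')\,dX\Big]=0,
\]
with $\psi_1=(1-\beta/2)\psi'+(a+1-\beta\kappa/2)\psi$. We substitute $X=\nu+dh$, where $h=F_X-F_\nu$, and use
\[
\int\Psi(t,s)\,d\nu(s)+\psi(t)u_\nu'(t)=u_{dv}(t).
\]
The function $u_{dv}$ has derivative $\cA v$ and vanishes at $+\infty$, while $h$ vanishes at $-\infty$. So we may integrate by parts without boundary terms, and we obtain
\begin{equation}\label{loop}
\begin{split}
\beta\,\E\int h\,\cA v\,dt=K+\E\Big[&\int\psi_1'h\,dt+\frac\beta2\iint\partial_t\partial_s\Psi\;h(t)h(s)\,dt\,ds\\
&+\beta\int\psi\varphi'\,dX\Big].
\end{split}
\end{equation}
The constant $K$ is built from $\nu$ and $\psi$. It does not depend on $M$ or $\varphi$.

By Eq.~\eqref{rigid} we have $\E\sup h^2\prec1$. Hence the first two terms in the bracket have expectation $\prec R^{-\theta/4}$. On the support of $\psi$ we have $\varphi'\prec R^{-1/4}$ and $|\psi|\le Cb/\rho$. Using Eq.~\eqref{rigid} again, $\E\int|\psi|\,dX\prec1$, so the third term is $\prec R^{-1/4}$. Subtracting Eq.~\eqref{loop} for $P$ from that for $P^-$ and using Eq.~\eqref{cutoff} proves Eq.~\eqref{Hsmall}.

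\subsection*{Comparison of the conditional laws}
Let $\delta=M^{-2}$, and for $\tau\in[T/2,T/2+1]$ put
\[
I(\tau)=\int_{\tau+\delta}^\infty H(s)\,|k'(s-\tau)|\,ds .
\]
The average of $I(\tau)$ over $\tau$ is at most $Ck(\delta)\int Hb\,dt$, and $k(\delta)\prec1$. The function $H$ takes non-negative integer values and has $O(M)$ jumps. So the set of $\tau$ for which $H$ does not vanish identically on $[\tau,\tau+\delta]$ has measure at most $C\int Hb\,dt+CM\delta$. By Eq.~\eqref{Hsmall} and Markov's inequality, there is a deterministic $\tau$ such that, with probability at least $1-R^{-c}$,
\begin{equation}\label{cut}
H=0\ \text{ on }[\tau,\tau+\delta]\qquad\text{and}\qquad I(\tau)\le R^{-c}.
\end{equation}

The event~\eqref{cut} depends only on the restrictions $Z$ and $Z^-$ of the two configurations to $t>\tau$. On this event, $P(\,\cdot\,|Z)$ and $P^-(\,\cdot\,|Z^-)$ are gases on $t\le\tau$ with the same number of particles. Their potentials differ by a constant plus
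\[
\Delta(t)=\varphi^-(t)-\varphi(t)+\int_{\tau+\delta}^\infty H(s)\,|k'(s-t)|\,ds .
\]
The integral increases from $0$ to $I(\tau)$ as $t$ runs from $-\infty$ to $\tau$. By Eq.~\eqref{class}, the variation of $\varphi^--\varphi$ on this range is $\prec R^{-1/2}$. So the variation of $\Delta$ is $\prec R^{-c}$.

Let $\Omega$ be the set of configurations on $t\le\tau$ that obey the bound~\eqref{rigid} there. After an integration by parts, $\sum_j\Delta(t_j)$ is constant on $\Omega$ up to an error $\prec R^{-c}$. By Markov's inequality, both conditional laws give $\Omega$ probability $1-O(M^{-5})$, except for a set of $(Z,Z^-)$ of probability $O(M^{-5})$. Outside the exceptional events, the two conditional laws are thus within $\prec R^{-c}$ in total variation. Averaging over the coupled pair $(Z,Z^-)$ and decreasing $c$ proves the proposition.\qed

\section{Proof of proposition~\ref{prop:signed}}\label{app:signed}

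Put $\ell=N^{-1/\alpha_m}$ and $\sigma=\cL(N\widetilde u_{V_N})$. By proposition~\ref{prop:expansion}, on $(0,\varepsilon/2]$ the density of $\sigma$ is
\[
\sum_{j=0}^m\alpha_j\lambda_j^{(N)}(x/\ell)^{\alpha_j}+O(Nx^{\alpha_{m+1}}).
\]
So there are constants $x_0$ and $\varepsilon_1<\varepsilon/4$ such that this density is positive on $[x_0\ell,2\varepsilon_1]$ and is $O((x/\ell)^\theta)$ on $(0,x_0\ell]$. We have to control the bounded non-negative function
\[
\zeta=N(\widetilde u_{V_N}-u_{V_N})=N(V_N-u_{V_N})\,1_{(0,\varepsilon]},\qquad \cL\zeta=\sigma-N\mu_{V_N}.
\]

First we show that $\zeta=0$ on $[\varepsilon_1,\varepsilon]$ for large $N$. Let $\chi$ be a smooth cutoff, equal to $1$ for $x\le2\varepsilon$ and to $0$ for $x\ge3\varepsilon$, and put
\[
w=\chi\cdot(V_N-V)-(u_{V_N}-u_V).
\]
Then $w=V_N-u_{V_N}$ on $(0,2\varepsilon]$, and $\|w\|_\infty\to0$ by Eq.~\eqref{stability}. Suppose that $w(t_0)>0$ with $\e^{t_0}\in[\varepsilon_1,\varepsilon]$. Fix a smooth function $f\ge0$ with $f(0)=0$ and $f=1$ outside $[-\frac12,\frac12]$. Then $w-2\|w\|_\infty f(\,\cdot-t_0)$ attains its global maximum at a point $t_1$ with $|t_1-t_0|\le\frac12$ and $w(t_1)>0$. This point lies outside $\supp\mu_{V_N}$, so $w$ is smooth near it. Eq.~\eqref{jump} gives $\cL w(t_1)\le C\|w\|_\infty=o(1)$. On the other hand, $\chi\cdot(V_N-V)\to0$ in $C^2(\R)$, so $\cL w(t_1)$ equals the density of $\mu_V$ at $t_1$ up to $o(1)$. That density is bounded below on $[\varepsilon_1/2,2\varepsilon]$, which is a contradiction. Thus $\zeta$ is continuous and vanishes for $x\ge\varepsilon_1$.

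Next we show that $\zeta\le C\log N$. On the open set $\{\zeta>0\}$ we have $\cL\zeta=\sigma\ge-\sigma_1$, where $\sigma_1$ has density $C(x/\ell)^\theta$ on $(0,x_0\ell]$. Let $\sigma_2$ have the same mass and constant density on $[\varepsilon,1]$. Then $u_{\sigma_1}-u_{\sigma_2}=O(\log N)$ everywhere. Lemma~\ref{lem:max}, applied to $\zeta+u_{\sigma_1}-u_{\sigma_2}$ with $S=\{\zeta=0\}$, gives the bound.

For $x>2\varepsilon_1$ it follows that $\cL\zeta=J*\zeta=O(x^{-\theta}\log N)$. Hence $\sigma=\nu+\sigma_3$, where
\[
\nu=\sigma|_{[x_0\ell,2\varepsilon_1]}+N\mu_{V_N}|_{(2\varepsilon_1,1]}
\]
is positive, and the density of $\sigma_3$ is bounded by $C(\e^{-\theta|t-\log\ell|}+\e^{-\theta|t|})\log N$. So $\sigma$ is a finite signed measure with a finite first moment. The measure $\sigma_3$ has total variation $O(\log N)$, and $u_{\sigma_3}$ is continuous and $O(\log^2N)$ on $(0,1]$.

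The function $(q*N\widetilde u_{V_N})'$ is a primitive of $\sigma$ that vanishes at $t=-\infty$, so it equals $F_\sigma$. This gives the stated series for $F_\sigma$. Applying $\cA$ gives $N\widetilde u_{V_N}=u_\sigma+{\rm const}$. Letting $t\to+\infty$ and using Eq.~\eqref{stability}, we see that $\sigma$ has mass $N$ and that the constant is $O(N)$. Therefore $\nu$ has mass $N+O(\log N)$, and $u_\nu$ is continuous and $O(N)$ on $(0,1]$.

Finally, $V_N\ge\widetilde u_{V_N}$ on $(0,1]$, with equality on $\supp\nu$, and the $V_N$ are uniformly H\"older continuous. So proposition~\ref{prop:rigid} and the remark after it apply to $U=NV_N$ and $\nu$, with $L=\log^3N$. Since $|F_\sigma-F_\nu|\le C\log N$, the remaining claims follow.\qed

\end{document}
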